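\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Mean convexity of complete hypersurfaces]{Mean convexity of complete hypersurfaces with nonnegative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete hypersurface of $\R^4$ with nonnegative scalar curvature is either mean convex or a cylinder over a plane curve. This analogue of Sacksteder's theorem is false in all higher dimensions. In $\R^{n+1}$ with $n \leq 7$, we show that such a hypersurface is mean convex unless it contains an affine $(n-1)$-plane, and that this in turn is false for $n \geq 8$. Neither embeddedness nor any condition at infinity is assumed.
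\end{abstract}

\maketitle

\section{Introduction}
The Gauss equation
\begin{equation}\label{Gauss}
R = H^2 - |h|^2
\end{equation}
relates the scalar curvature $R$ of a hypersurface $f: M^n \rightarrow \R^{n+1}$ to its second fundamental form $h$ and its mean curvature $H = \tr h$. Throughout, hypersurfaces are smooth, connected, immersed and without boundary. We call $M$ \emph{mean convex} if it has a continuous unit normal for which $H \geq 0$. When $R > 0$, mean convexity is immediate from (\ref{Gauss}). When only $R \geq 0$, the mean curvature may change sign across the set where $h = 0$. Whether it does so decides whether the scalar curvature operator is (degenerate) elliptic on $M$.

For sectional curvature the corresponding question has a classical answer. By theorems of Sacksteder \cite{S1} and Hartman and Nirenberg \cite{HN}, a complete hypersurface with nonnegative sectional curvature either bounds a convex set or is a cylinder $\gamma \times \R^{n-1}$ over a plane curve $\gamma$. For scalar curvature, Huang and Wu \cite{HW1} proved that embedded hypersurfaces with $R \geq 0$ are mean convex if they are closed, or complete and asymptotically flat. Results of this kind are the basis of their treatment of the equality cases in the positive mass theorem and the Penrose inequality for graphs (\cite{HW1}, \cite{HW2}). Ghomi \cite{G} recently extended the closed case to immersions and to curved ambient spaces.

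Less is known for general complete hypersurfaces. The graph of $x_1^3$ shows that $H$ can change sign. When it does, the set across which the sign changes is unbounded in the embedded case \cite{HW1}, and $\{h = 0\}$ contains a nonempty closed set on which no function with positive definite Hessian has a local maximum \cite{G}. This leaves open whether cylinders are the only exceptions, as they are in Sacksteder's theorem. In this paper we answer that question in every dimension.

We say that $M$ \emph{contains an $(n-1)$-plane} if $f$ maps a submanifold of $M$ isometrically onto an affine subspace of dimension $n-1$. Our starting point is:

\begin{thm}\label{Main1}
Let $M$ be a complete hypersurface of $\R^{n+1}$ with $R \geq 0$, where $2 \leq n \leq 7$. Then $M$ is mean convex or contains an $(n-1)$-plane.
\end{thm}

\noindent In particular, such a hypersurface is mean convex if it contains no straight line. For $n = 3$ the dichotomy of Sacksteder holds in full:

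\begin{thm}\label{Main2}
Let $M$ be a complete hypersurface of $\R^4$ with $R \geq 0$. Then $M$ is mean convex or is a cylinder over a plane curve.
\end{thm}

Both restrictions on the dimension are sharp:

\begin{thm}\label{Main3}
\begin{enumerate}
\item[(a)] For each $n \geq 4$ there is a smooth entire graph in $\R^{n+1}$ with $R \geq 0$ and $R \not\equiv 0$ that is not mean convex.
\item[(b)] For each $n \geq 8$ there is a properly immersed hypersurface of $\R^{n+1}$ with $R \geq 0$ that is not mean convex and contains no $(n-1)$-plane.
\end{enumerate}
\end{thm}

\begin{rem}
Theorem \ref{Main1} uses the stable Bernstein theorem in $\R^n$. For $n = 6$ and $n = 7$ we take it from the recent preprints \cite{Maz} and \cite{HLW}. Theorem \ref{Main2} needs only the classical case $n = 3$.
\end{rem}

To prove Theorem \ref{Main1} we show that a change of sign forces $M$ to be tangent to a hyperplane along a complete stable minimal hypersurface of that hyperplane. After reflecting the pieces of $M$ on which $H < 0$, the level sets of a height function become mean convex, as in \cite{HW1}. They trap an area-minimizing hypersurface. The height function is a subsolution on this hypersurface and attains its maximum there, which forces $h$ to have rank at most one along it (compare Mooney \cite[Section 5]{Mo}). It follows that the hypersurface never leaves the region where $M$ is graphical, so it is complete. Theorem \ref{Main2} is then obtained by the method of conformal perturbations developed in \cite{AR}, \cite{L} and \cite{CEM}. The examples in Theorem \ref{Main3} are built from positive strict supersolutions of the Jacobi equation on a minimal hypersurface.

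Section \ref{Prelims} collects the tools we need. The three theorems are proved in Sections \ref{FirstProof}, \ref{SecondProof} and \ref{ThirdProof}. Section \ref{Discussion} comments on the two critical dimensions and on what remains open.

\section{Preliminaries}\label{Prelims}
We write $g$ for the induced metric and $\nu$ for a unit normal, and we define $h$ by $\nabla^2 f = h\,\nu$. If $R \geq 0$, then (\ref{Gauss}) gives $|H| \geq |h|$, so that
$$F := \{H = 0\} = \{h = 0\}.$$

\subsection{Traces on Hyperplanes}
Suppose that $H \geq |h|$ at a point. For a hyperplane $T$ of the tangent space, with unit normal $e$, we have
\begin{equation}\label{Trace}
\tr_T h = H - h(e,e) \geq |h| - h(e,e) \geq 0.
\end{equation}
If $\tr_T h = 0$, then $h = |h|\, e \otimes e$, that is, $h(\xi,\cdot) = 0$ for all $\xi \in T$. This observation is used in \cite[Section 5]{Mo} on the tangent planes of a minimal hypersurface. See also \cite[Section 2]{HW1}.

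Now let the hypersurface be the graph of a $C^2$ function $w$, and assume that $H \geq |h|$ for the upward normal. Then $g = I + \nabla w \otimes \nabla w$, and $h$ is a positive multiple of $D^2w$. If $T \subset \R^n$ is a hyperplane and $q$ is the projection of $\nabla w$ to $T$, then (\ref{Trace}) reads, in terms of the Euclidean trace,
\begin{equation}\label{GraphTrace}
\tr_T D^2w \geq \frac{D^2w(q,q)}{1+|q|^2},
\end{equation}
with equality only if $D^2w(\xi,\cdot) = 0$ for all $\xi \in T$. We also have
\begin{equation}\label{Subcal}
\dv X_{\delta} \geq 0, \quad X_{\delta} := \frac{\nabla w}{\sqrt{\delta^2 + |\nabla w|^2}}, \quad 0 < \delta \leq 1.
\end{equation}
Indeed, $\dv X_{\delta}$ has the sign of $(\delta^2 + |\nabla w|^2)\Delta w - D^2w(\nabla w, \nabla w)$. This expression is affine in $\delta^2$. It is nonnegative at $\delta = 1$ because $H \geq 0$, and at $\delta = 0$ by (\ref{GraphTrace}) with $T \perp \nabla w$.

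\subsection{Reflections}
Changing the sign of $h$ across $F$ is a familiar source of non-rigidity for hypersurfaces, see \cite{S2}. We need it in the following form.

\begin{lem}\label{Flip}
Assume that $M$ is simply connected, and let $\sigma: M \setminus F \rightarrow \{-1,1\}$ be locally constant. Then there is a $C^2$ isometric immersion of $(M,g)$ in $\R^{n+1}$, with a $C^1$ unit normal, whose second fundamental form is $\sigma h$ (extended by zero to $F$).
\end{lem}
\begin{proof}
A segment in a coordinate ball either misses $F$, in which case $\sigma$ is constant on it, or contains a zero of $h$. Hence $\sigma h$ is locally Lipschitz. It satisfies the Gauss equations everywhere and the Codazzi equations off $F$. Its derivatives vanish almost everywhere on $F$, so the Codazzi equations hold in the sense of distributions. Under these conditions the linear system for the frame $(df,\nu)$ has local solutions, see \cite{Mar}, where coefficients in $L^p$ with $p > n$ are allowed. The solutions are $C^1$ because the coefficients are continuous. As in the smooth case, they give local immersions which patch together on the simply connected manifold $M$.
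\end{proof}

By uniqueness for ODEs, on a connected open set a $C^2$ immersion and its normal are determined by the two fundamental forms, up to an isometry of $\R^{n+1}$.

\subsection{Minimal Hypersurfaces}
By an \emph{area-minimizing boundary} we mean the support $S$ of the perimeter measure of a set that minimizes perimeter under compactly supported changes. We use the standard existence, compactness and regularity theory, see \cite{Si}. In particular, in ambient dimension at most seven $S$ is smooth, and convergence of such boundaries is locally smooth. The Harnack inequality of Bombieri and Giusti \cite{BG} has the following consequence, which for smooth $S$ is the usual strong maximum principle.

\begin{thm}\label{SMP}
Let $S$ be an area-minimizing boundary in an open subset of $\R^n$. Let $v$ be $C^1$ near $S$, and nonnegative and weakly superharmonic on $S$. Then $S \cap \{v = 0\}$ is open in $S$.
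\end{thm}

The stable Bernstein theorem is proved in \cite{dCP}, \cite{FS}, \cite{P} for $n = 3$, in \cite{CL} for $n = 4$, in \cite{CLMS} for $n = 5$, in \cite{Maz} for $n = 6$, and in \cite{HLW} for $n = 7$. It is trivial for $n = 2$.

\begin{thm}\label{Bernstein}
For $2 \leq n \leq 7$, a complete, connected, two-sided, stable minimal immersed hypersurface of $\R^n$ is a hyperplane.
\end{thm}

\subsection{Geodesic Discs}
The next result goes back to Hartman \cite{Ha}. See also \cite[Chapter 4]{SST} and \cite[Section 1]{Ca}.

\begin{thm}\label{Hartman}
On a complete, connected, noncompact surface with Gauss curvature $K$, let $D_s$ be the geodesic disc of radius $s$ about a fixed point. For almost every $s$, the set $\partial D_s$ is a finite union of piecewise smooth closed curves. Its length $L(s)$ satisfies
$$L'(s) \leq 2\pi - \int_{D_s} K$$
in the sense of distributions on $(0,\infty)$.
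\end{thm}

\section{Proof of Theorem \ref{Main1}}\label{FirstProof}
In this section $M$ is complete, satisfies $R \geq 0$, and is not mean convex. The dimension $n \geq 2$ is arbitrary until the last step.

The universal cover of $M$ has a global unit normal, and $H$ takes both signs on it. Otherwise we could arrange that $H \geq 0$ there, and $H \not\equiv 0$ because $M$ is not a hyperplane. Deck transformations preserve $H\nu$, so they would preserve $\nu$, and $M$ would be mean convex. A plane in the cover projects to a plane in $M$. We may thus assume that $M$ is simply connected and that $H$ takes both signs.

Let $\tilde f$ be the immersion given by Lemma \ref{Flip} for $\sigma = \operatorname{sgn} H$, and let $\tilde\nu$ be its normal. Its second fundamental form $\tilde h$ satisfies $\tr \tilde h \geq |\tilde h|$ everywhere. Let $D$ be a component of $\{H > 0\}$, and let $O$ be a component of $M \setminus \overline{D}$ that meets $\{H < 0\}$. Then $\emptyset \neq \partial O \subset \partial D \subset F$.

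\begin{lem}\label{Hyperplane}
The set $\partial O$ is connected, and $\tilde f$ has the same affine tangent hyperplane at all of its points.
\end{lem}
\begin{proof}
The set $M \setminus O$ is connected, since it is the union of $\overline D$ and the other components of $M \setminus \overline D$, each of which has boundary points in $\overline D$. When a simply connected manifold is the union of two closed connected sets, their intersection is connected (unicoherence, see \cite[\S 57]{K}). Hence $\partial O = \overline O \cap (M \setminus O)$ is connected.

Apply Lemma \ref{Flip} again, with the sign $-\sigma$ on $O \setminus F$ and $\sigma$ elsewhere, to get an immersion $\hat f$ with normal $\hat\nu$. We may assume that $(\hat f, \hat\nu) = (\tilde f, \tilde\nu)$ on $D$. On $O$ we have $(\hat f, -\hat\nu) = (\Phi \circ \tilde f, d\Phi(\tilde\nu))$ for an isometry $\Phi$ of $\R^{n+1}$. Let $x \in \partial O \subset \overline D \cap \overline O$. By continuity, $\Phi$ fixes $\tilde f(x)$, fixes the tangent vectors there, and reverses $\tilde\nu(x)$. Thus the tangent hyperplane at $x$ is the fixed point set of $\Phi$.
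\end{proof}

Write $\tilde f = (\pi, w) \in \R^n \times \R$, with coordinates chosen so that $\partial O$ lies in the closed set
$$Y := \{w = 0,\ \tilde\nu = e_{n+1}\}.$$
On the open set $\Omega := \{\tilde\nu \cdot e_{n+1} > 0\} \supset Y$ the map $\pi$ is a local diffeomorphism. We give $\Omega$ the flat metric pulled back by $\pi$, and we compute derivatives and perimeters in this metric. Locally in $\Omega$, the immersion $\tilde f$ is the graph of $w$, so (\ref{GraphTrace}) and (\ref{Subcal}) hold.

Let $Z$ be the component of $Y$ that contains $\partial O$. Then $M \setminus Z$ is the disjoint union of the open sets
$$O_1 := O \setminus Z, \quad O_2 := M \setminus (\overline O \cup Z).$$
Both are nonempty, because the interior of $Y$ lies in $F$, while $O$ and $M \setminus \overline O$ both meet $M \setminus F$. Hence $\emptyset \neq \partial O_i \subset Z$. Set
$$V_i := O_i \cap \Omega \cap \{w > 0\}, \quad i = 1, 2.$$

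\begin{lem}\label{BothSides}
The set $Z$ meets both $\overline{V_1}$ and $\overline{V_2}$.
\end{lem}
\begin{proof}
We argue as in \cite[Proposition 3.1]{HW1}. Let $x \in \partial O_i$, and suppose that $w \leq 0$ in $O_i \cap B_{2r}(x)$ for some small $r$. Take a point of $O_i \cap B_r(x)$, and let $B$ be the largest ball in $O_i$ centered there. Then $\overline B \subset B_{2r}(x)$, and $\partial B$ contains a point of $Z$, at which $w = 0$ and $\nabla w = 0$. By (\ref{Subcal}) with $\delta = 1$, the strong maximum principle and the Hopf lemma, $w \equiv 0$ in $B$. So $\overline B$ is a connected subset of $Y$ that meets $Z$. Thus $\overline B \subset Z$, which contradicts $B \subset O_i$.
\end{proof}

\begin{lem}\label{Trapped}
There is an area-minimizing boundary $S$ in $\Omega$ that meets $Z$ and on which $w \leq 0$.
\end{lem}
\begin{proof}
We use the fields $X_{\delta}$ as subcalibrations, in the manner of \cite{DP}. Fix $i$, and for $t > 0$ let $v_t := \min\{w_+/t, 1\}\,1_{O_i}$. This function is locally Lipschitz in $\Omega$ because $w = 0$ on $\partial O_i$. Its gradient is a nonnegative multiple of $\nabla w$, and $v_t \rightarrow 1_{V_i}$ as $t \rightarrow 0$.

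Let $U \subset\subset \Omega$ be open, and let $\eta \geq 0$ be a $BV$ function with compact support in $U$. By (\ref{Subcal}) we have $\int X_{\delta} \cdot D\eta \leq 0$, hence $\int_U X_{\delta} \cdot \nabla v_t \leq |D(v_t - \eta)|(U)$. Letting $\delta \rightarrow 0$ gives
\begin{equation}\label{Submin}
|Dv_t|(U) \leq |D(v_t - \eta)|(U).
\end{equation}
For a cutoff function $0 \leq \zeta \leq 1$, the choice $\eta = \zeta v_t$ yields $\int \zeta |\nabla v_t| \leq \int |\nabla \zeta|$. Thus $V_i$ has locally finite perimeter in $\Omega$.

Next, let $E$ be a set of locally finite perimeter with $V_i \setminus E \subset\subset U$. Combine (\ref{Submin}) for $\eta = v_t - \min\{v_t, 1_E\}$ with the standard inequality
$$|D\max\{v_t,1_E\}|(U) + |D\min\{v_t,1_E\}|(U) \leq |Dv_t|(U) + P(E;U).$$
We get $|D\max\{v_t,1_E\}|(U) \leq P(E;U)$, and letting $t \rightarrow 0$,
\begin{equation}\label{Union}
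P(E \cup V_i; U) \leq P(E;U).
\end{equation}

Now exhaust $\Omega$ by open sets $U_j \subset\subset U_{j+1}$. Let $E_j$ minimize $P(\cdot\,;U_{j+1})$ among the sets that agree with $V_1$ outside $U_j$. By (\ref{Union}) we may replace $E_j$ by $E_j \cup V_1$. By (\ref{Union}) applied to $\Omega \setminus E_j$ and $V_2$, we may then replace $E_j$ by $E_j \setminus V_2$. So we can assume that $V_1 \subset E_j \subset \Omega \setminus V_2$.

A subsequence converges to a set that minimizes perimeter in $\Omega$. Its boundary $S$ splits $\Omega \setminus S$ into two disjoint open sets, one containing $V_1$ and the other $V_2$. Since $V_1 \cup V_2 = \Omega \cap \{w > 0\}$, we have $w \leq 0$ on $S$. By Lemma \ref{BothSides}, the connected set $Z \subset \Omega$ lies in neither of the two open sets. It therefore meets $S$.
\end{proof}

\begin{lem}\label{Open}
The set $S \cap Y$ is open in $S$ and closed in $M$. At its regular points, $h(\xi,\cdot) = 0$ for all $\xi$ tangent to $S$.
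\end{lem}
\begin{proof}
The set is closed in $M$ because $Y$ is closed in $M$ and contained in $\Omega$. Let $x \in S \cap Y$, and let $C > 0$ be a bound for $|D^2w|$ near $x$. By (\ref{GraphTrace}), near $x$ we have
$$\tr_T D^2(e^{Cw}) = Ce^{Cw}\left(\tr_T D^2w + C|q|^2\right) \geq 0$$
for every hyperplane $T$. Since $S$ is stationary, $1 - e^{Cw}$ is weakly superharmonic on $S$ near $x$. It is nonnegative and vanishes at $x$, so Theorem \ref{SMP} gives $w = 0$ on $S$ near $x$.

At a regular point of $S$ near $x$, with tangent plane $T$, we now have $q = 0$ and $\tr_T D^2w = \Delta_S w = 0$. Equality holds in (\ref{GraphTrace}), so $D^2w(\xi,\cdot) = 0$ for $\xi \in T$. The same then holds for $\tilde h$ and for $h$. In particular the $C^1$ function $|\nabla w|^2$ has zero tangential gradient on $S$ near $x$, and it vanishes at $x$. By Theorem \ref{SMP} again, $\nabla w = 0$ on $S$ near $x$.
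\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Main1}}]
Since $n \leq 7$, the boundary $S$ is smooth. Let $\Sigma$ be a component of $S \cap Y$, which is nonempty by Lemma \ref{Trapped}. By Lemma \ref{Open}, $\Sigma$ is a hypersurface without boundary that is closed in $M$, so it is complete in the metric induced by $g$. On $Y$ the metric $g$ agrees with the flat one. Hence $\pi: \Sigma \rightarrow \R^n$ is a complete, two-sided, stable minimal immersion. By Theorem \ref{Bernstein} it is an isometry onto a hyperplane of $\R^n$.

The isometric immersion $\tilde f$ thus maps the geodesics of $\Sigma$ to straight lines, so they are geodesics of $M$. Since $h$ vanishes on $T\Sigma$, the original immersion $f$ also maps them to straight lines. Therefore $f$ maps $\Sigma$ isometrically onto an $(n-1)$-plane.
\end{proof}

\begin{rem}\label{AllDims}
The lemmas above hold for all $n$. Along curves in the regular part of $S \cap Y$, the frames of $f$ and $\tilde f$ solve the same ODE, by Lemma \ref{Open}. So in every dimension $M$ is tangent to a fixed hyperplane along a stable minimal hypersurface of that hyperplane, which is complete apart from a singular set of dimension at most $n-8$.
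\end{rem}

\section{Proof of Theorem \ref{Main2}}\label{SecondProof}
Let $M^3$ be complete with $R \geq 0$, and not mean convex. By Theorem \ref{Main1} it contains a $2$-plane. Write $f = (y,z) \in \R^2 \times \R^2$, with coordinates chosen so that this plane is parallel to $\R^2 \times \{0\}$. We will show that $\partial_{y_1}$ and $\partial_{y_2}$ are everywhere tangent to $M$. For this purpose we may assume that $M$ is simply connected.

Call a surface in $M$ a \emph{leaf} if $f$ maps it isometrically onto a plane $\{z = \text{const.}\}$. Leaves are properly embedded and totally geodesic. Their union $\mathcal{P}$ is nonempty, and it is closed by the Arzel\`a--Ascoli theorem. The closed form
$$\omega := dy_1 \wedge dy_2$$
satisfies $\omega \leq dA$ on every oriented surface in $M$, where $dA$ is the area element of $g$. A complete connected surface on which $\omega = dA$ is a leaf, since on it $z$ is constant and $y$ is a local isometry.

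Suppose that $\mathcal{P} \neq M$. Choose $o \notin \mathcal{P}$ so close to a point of $\partial \mathcal{P}$ that $r := \operatorname{dist}(o,\mathcal{P})$ is less than a third of the injectivity radius at $o$. Let $d$ be the distance from $o$ and $B_s := \{d < s\}$. Let $\Pi$ be a leaf that meets $\overline{B_r}$. Since $M$ is simply connected, $\Pi$ bounds a region $E_0$. We orient $M$ so that $\omega = dA$ on $\Pi = \partial E_0$.

As in \cite{L} and \cite{CEM}, we shrink the metric near $o$. Let
$$v := \exp\left(-\frac{\Lambda}{4r^2 - d^2}\right) \text{ in } B_{2r}, \quad v := 0 \text{ elsewhere}.$$
For $\Lambda$ large we have $\Delta v > 0$ in $B_{2r} \setminus B_{r/2}$. For $0 < t < 1/2$, the metric $g_t := (1-tv)^4g$ has scalar curvature
$$R_t = (1-tv)^{-5}\left(8t\Delta v + (1-tv)R\right).$$
Thus $R_t \geq 0$ outside $B_{r/2}$, and $R_t > 0$ in $B_{2r} \setminus B_{r/2}$.

\begin{lem}\label{Excess}
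There is an area-minimizing boundary $S_t$ in $(M,g_t)$ that meets $B_{2r}$ and satisfies
\begin{equation}\label{ExcessBound}
\int_{S_t} (dA - \omega) \leq C_0t,
\end{equation}
where $C_0$ does not depend on $t$.
\end{lem}
\begin{proof}
Exhaust $M$ by open sets $U_j \subset\subset U_{j+1}$ containing $B_{3r}$. Let $E_j$ minimize the $g_t$-perimeter in $U_{j+1}$ among the sets that agree with $E_0$ outside $U_j$. Comparison with $E_j \cup B_{2r}$ bounds the area of $\partial E_j$ in $B_{2r}$ independently of $j$ and $t$.

The area element of $g_t$ is $(1-\beta)\,dA$, where $\beta := 1 - (1-tv)^4 \in [0,4t]$ is positive exactly in $B_{2r}$. By Stokes' theorem, the integral of $\omega$ over the reduced boundary $\partial^*E_j \cap U_{j+1}$ is the $g$-area of $\Pi \cap U_{j+1}$. Comparison with $E_0$ therefore gives
$$\int_{\partial^* E_j \cap U_{j+1}} (dA - \omega) + \int_{\Pi} \beta\,dA \leq \int_{\partial^* E_j} \beta\,dA \leq C_0t.$$
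The first integrand is nonnegative, and the second term is positive and independent of $j$. A subsequential limit as $j \rightarrow \infty$ has the required properties.
\end{proof}

\begin{lem}\label{Meets}
For $t$ small, $S_t$ meets $B_{r/2}$.
\end{lem}
\begin{proof}
Let $\Sigma$ be a component of $S_t$ that meets $B_{2r}$, with the metric induced by $g_t$. By the monotonicity formula its area is at least some $a_0 > 0$ independent of $t$. Take $t < a_0/C_0$. Then $\Sigma$ is not compact, since otherwise $\int_{\Sigma}\omega = 0$ and (\ref{ExcessBound}) would fail.

We use the notation of Theorem \ref{Hartman} on $\Sigma$, and we let $\mathcal{A}(s)$ be the area of $D_s$. For large $s$ the set $\partial D_s$ lies outside $B_{2r}$, so $y$ does not increase its length. By (\ref{ExcessBound}) and the isoperimetric inequality for closed plane curves,
$$0 < \mathcal{A}(s) - C_0t \leq \int_{D_s}\omega = \int_{\partial D_s} y_1\,dy_2 \leq \frac{L(s)^2}{4\pi}$$
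for almost every large $s$. Since $\mathcal{A}' = L$, this says that $(\sqrt{\mathcal{A} - C_0t}\,)' \geq \sqrt{\pi}$. Integrating and using the displayed inequality once more, we find $s_0 \geq 0$ such that
\begin{equation}\label{Length}
L(s) \geq 2\pi(s - s_0) \quad \text{for almost every } s > 0.
\end{equation}

The stability inequality and the Gauss equation for $\Sigma$ give (see \cite{FS})
$$\frac{1}{2}\int_{\Sigma} R_t\,\zeta^2 \leq \int_{\Sigma} \left(|\nabla \zeta|^2 + K\zeta^2\right)$$
for compactly supported Lipschitz $\zeta$. Following \cite{P} and \cite{Ca}, we take $\zeta$ to be a function of the intrinsic distance $s$, namely
$$\zeta(s) := \left(1 - \frac{\log(1+s)}{\log \rho}\right)_+, \quad \rho > 1.$$
The function $-(\zeta^2)'$ is nonnegative and Lipschitz, and its integral is $1$. Testing Theorem \ref{Hartman} against it, and using $L(0+) = 0$, we obtain
$$\int_{\Sigma} K\zeta^2 = -\int_0^{\infty} (\zeta^2)'\left(\int_{D_s}K\right)ds \leq 2\pi - \int_0^{\infty} L\,(\zeta^2)''\,ds.$$
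We have $(\zeta^2)'' - \zeta'^2 \geq 0$ and $\int_0^\infty s\,(\zeta^2)''\,ds = 1$. Hence (\ref{Length}) gives
\begin{align*}
\frac{1}{2}\int_{\Sigma} R_t\,\zeta^2 &\leq 2\pi - 2\pi\int_0^{\infty} (s-s_0)\left[(\zeta^2)'' - \zeta'^2\right]ds \\
&\leq 2\pi\int_0^{\infty} s\,\zeta'^2\,ds + 4\pi s_0|\zeta'(0)| \leq \frac{2\pi + 4\pi s_0}{\log \rho}.
\end{align*}
If $\Sigma$ missed $B_{r/2}$, then $R_t$ would be nonnegative on $\Sigma$ and positive somewhere on it. Letting $\rho \rightarrow \infty$ shows that this is impossible.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Main2}}]
Along a sequence $t \rightarrow 0$, the surfaces $S_t$ converge locally smoothly to an area-minimizing boundary in $(M,g)$. The limit meets $\overline{B_{r/2}}$ by Lemma \ref{Meets}, and $\omega = dA$ on it by (\ref{ExcessBound}). Its components are therefore leaves, which contradicts the definition of $r$. We conclude that $\mathcal{P} = M$.

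Thus $\partial_{y_1}$ and $\partial_{y_2}$ are everywhere tangent to the original hypersurface. They define commuting vector fields on it, which are complete because they have unit length. Their flows identify $M$ with $\R^2 \times y^{-1}(0)$, and $f$ with the product of the identity and the plane curve $z|_{y^{-1}(0)}$.
\end{proof}

\section{Proof of Theorem \ref{Main3}}\label{ThirdProof}
We construct the examples for $n = 4$ and $n = 8$. Products with Euclidean spaces then cover the remaining dimensions. Constants below do not depend on the small parameter $\epsilon > 0$.

\begin{proof}[{\bf Proof of Theorem \ref{Main3}(a)}]
For $y \in \R^3$ let $\psi(y) := (1+|y|^2)^{-1/4}$. Direct computation gives
$$-\Delta\psi \geq \tfrac14\psi^5, \quad |D^2\psi| + |\nabla\psi|^2 \leq C\psi^5.$$
Let $\chi$ be the square of a nonzero function in $C_0^{\infty}((1,2))$, so that $\chi'^2 \leq C\chi$. Set
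$$u(x,y) := x^3 - \epsilon\chi(x)\psi(y), \quad (x,y) \in \R \times \R^3.$$
For $x \notin (1,2)$ the graph of $u$ has $R = 0$, and $H$ has the sign of $x$.

For $x \in (1,2)$ the gradient of $u$ is bounded, and $u_{xx} \geq 5$ when $\epsilon$ is small. Let the indices $a,b$ refer to $y$. Separating the terms that contain $u_{xx}$ in (\ref{Gauss}), we get
$$(1+|\nabla u|^2)R = 2u_{xx}\sum_{a,b}(g^{xx}g^{ab} - g^{xa}g^{xb})u_{ab} + O\Big(\sum_a u_{xa}^2 + \sum_{a,b}u_{ab}^2\Big).$$
Here $g^{xx}g^{ab} - g^{xa}g^{xb} = g^{xx}\delta_{ab} + O(\epsilon^2)$, and $g^{xx}$ is bounded below by a positive constant. The first term is thus at least $c\epsilon\chi\psi^5$ with $c > 0$, while the second is $O(\epsilon^2\chi\psi^5)$. For small $\epsilon$ we obtain $R \geq 0$, with $R > 0$ where $\chi > 0$.
\end{proof}

The second example is a thin tube, with figure-eight cross-section, around a minimal hypersurface $\Sigma \subset \R^4 \times \R^4$ found by Bombieri, De Giorgi and Giusti \cite{BDG}. This hypersurface is $\Sigma = \{|x| = \xi(|y|)\}$, where $\xi = \xi(\eta)$ is the smooth even solution of
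\begin{equation}\label{ODE}
\frac{\xi''}{1+\xi'^2} = 3\left(\frac{1}{\xi} - \frac{\xi'}{\eta}\right), \quad \xi(0) = 1.
\end{equation}
Let $N$ be its unit normal pointing into $\{|x| > \xi(|y|)\}$, let $A = dN$ be its shape operator, and let $\rho$ be the distance from the origin.

\begin{lem}\label{Leaf}
The hypersurface $\Sigma$ is properly embedded, $\rho \geq 1$ on it, and $0 < |A| \leq 4/\rho$. The function $\psi := \rho^{-5/2}$ satisfies
\begin{equation}\label{Supersol}
-\Delta_{\Sigma}\psi \geq \left(\theta|A|^2 + \tfrac{1}{20}\rho^{-2}\right)\psi, \quad \theta := \tfrac{31}{30}.
\end{equation}
\end{lem}
\begin{proof}
Let $\tau := \eta/\xi$. We claim that
\begin{equation}\label{Invariant}
\tau^3 < \xi' < \tau \quad \text{for } \eta > 0.
\end{equation}
This holds for small $\eta$ because $\xi''(0) = 3/4$. Consider a first point where it fails. There $\tau < 1$, since $\tau = 1$ would give $\xi' = 1$, and then $\xi \equiv \eta$ by uniqueness for (\ref{ODE}). We have
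$$\xi\tau' = 1 - \tau\xi', \quad \xi\xi'' = 3(1+\xi'^2)(1 - \xi'/\tau).$$
If $\xi' = \tau$ at this point, then $\xi\,(\tau - \xi')' = 1-\tau^2 > 0$. If $\xi' = \tau^3$, then $\xi\,(\xi' - \tau^3)' = 3(1-\tau^2)^2(1-\tau^4) > 0$. Both are impossible at a first point of failure, so (\ref{Invariant}) holds. In particular $\xi$ is defined for all $\eta$, and $\xi \geq 1$.

Put $\lambda_1 := 1/(\xi\sqrt{1+\xi'^2})$ and $\lambda_2 := \xi'/(\eta\sqrt{1+\xi'^2})$. The principal curvatures of $\Sigma$ are $\lambda_1$ and $-\lambda_2$, three times each, and $-3(\lambda_1 - \lambda_2)$. Let
$$\alpha := \rho(\lambda_1 - \lambda_2), \quad \beta := \rho^{-1}(\lambda_1+\lambda_2)(\xi^2 - \eta^2), \quad t := \rho^{-1}(x,y) \cdot N.$$
Then $2t = \alpha + \beta$, and (\ref{Invariant}) says that $0 < \alpha < \beta$. Since $\lambda_1^2\xi^2 + \lambda_2^2\eta^2 = 1$, we obtain
$$\rho^2|A|^2 = 6 + 9\alpha^2 - 3\alpha\beta \leq 6 + 6t^2.$$
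On the other hand, $\Delta_{\Sigma}\rho^2 = 14$ and $|\nabla\rho|^2 = 1-t^2$, so
$$-\frac{\Delta_{\Sigma}\psi}{\psi} = \frac{25 + 45t^2}{4\rho^2} \geq \frac{\theta(6+6t^2) + 1/20}{\rho^2}. \qedhere$$
\end{proof}

For a plane curve $\gamma = (a,b)$ parametrized by arclength, we write $m = (m_1,m_2) := (b',-a')$ for its normal and $p := \gamma \cdot m$ for its support function. Its curvature $\kappa$ is given by $m' = \kappa\gamma'$.

\begin{lem}\label{Oval}
There is a closed convex curve, oriented counterclockwise, that agrees with $\{b = |a|^{101}/101\}$ near the origin, and away from the origin is smooth and satisfies
\begin{equation}\label{OvalIneq}
\kappa > 0, \quad p > 0, \quad \theta p - am_1 > \frac{m_1^2}{\kappa}, \quad p \leq C\kappa, \quad |m_1||\gamma|^2 \leq Cp.
\end{equation}
\end{lem}
\begin{proof}
Begin with the boundary of the convex region
$$G_-(a) := \frac{|a|^{101}}{101} \leq b \leq \frac{5-a^2}{404} =: G_+(a), \quad |a| \leq 1.$$
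On the lower arc the third inequality reads
$$(\theta-1)aG_-' - \theta G_- > \frac{G_-'^2(1+G_-'^2)}{G_-''}.$$
The left side is $\frac73 G_-$ and the right side is at most $\frac{202}{100}G_-$. On the upper arc it reads
$$\theta G_+ - (\theta-1)aG_+' > \frac{G_+'^2(1+G_+'^2)}{|G_+''|}.$$
Here the left side exceeds $1/101$ and the right side does not. At each of the two corners, $\theta p - am_1$ is linear in $m$ and positive for the two extreme normals, hence for all supporting normals.

To round the corners, regard $p$ as a function of the angle $\vartheta$ of $m$. Then $1/\kappa = p + p_{\vartheta\vartheta}$, which vanishes on the two intervals corresponding to the corners, and $a = p\cos\vartheta - p_{\vartheta}\sin\vartheta$. So the third inequality is a strict linear differential inequality for $p$. It holds with a uniform margin near these intervals, where $p$ is $C^{1,1}$. Let $p_{\delta}$ be the mollification of $p$ at scale $\delta$. Replace $p$ by $p + \chi\,(p_{\delta} + \delta - p)$, where the cutoff $\chi$ equals $1$ near the two intervals and vanishes near $\vartheta = -\pi/2$. For small $\delta$ the first three inequalities then hold away from the origin.

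The last two follow from compactness and the fact that, near the origin, $p \sim |a|^{101}$, $|m_1| \sim |a|^{100}$ and $\kappa \sim |a|^{99}$ up to constant factors.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Main3}(b)}]
Let $\gamma$ run from the origin once around the curve of Lemma \ref{Oval}, and then once around its mirror image in the $a$-axis. This is a smooth closed immersed curve, since its two branches at the origin are $b = \pm a^{101}/101$. Let $\phi := \epsilon\psi$, with $\psi$ as in Lemma \ref{Leaf}, and define $f: \Sigma \times \mathbb{S}^1 \rightarrow \R^9$ by
$$f(\cdot\,,s) := \mathrm{id} + \phi\,\big(a(s)N + b(s)e_9\big).$$
We have $\phi \leq \epsilon\rho^{-2}$ and $|\nabla\phi| + |\nabla^2\phi| \leq C\phi$. Since $A$ is bounded, so is $\nabla A$, by interior estimates for minimal graphs.

Let $\{E_i\}$ be an orthonormal frame of $\Sigma$, and let $B := I + \phi aA$. Then
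$$f_i = BE_i + \phi_i(aN + be_9), \quad f_s = \phi\,(a'N + b'e_9).$$
The vectors $f_i$ and $f_s/\phi$ are orthonormal up to errors $O(\epsilon)$, so $f$ is an immersion. It is proper because $\Sigma$ is properly embedded and $\phi$ is bounded. A nonvanishing normal field is
$$\mu := m_1N + m_2e_9 - p\,W, \quad W := B^{-1}\nabla\phi.$$
The form $Q := d\mu \cdot df$ equals $|\mu|h$, where $h$ is taken with respect to the normal $-\mu/|\mu|$. Differentiating $\mu$ gives
\begin{align*}
Q_{ss} &= \phi\kappa, \\
Q_{is} &= \phi a'p\,AE_i \cdot W = O(|p|\phi^2), \\
Q_{ij} &= m_1(AB)_{ij} - p\,\nabla^2_{ij}\phi + O(|p|\phi^2).
\end{align*}

Consider a point with $\gamma(s) \neq 0$ on the upper loop, and let $T := \ker ds$. The metric on $T$ is $B^2 + |\gamma|^2d\phi \otimes d\phi$. Minimality gives $\tr(AB^{-1}) = -\phi a|A|^2 + O(a^2\phi^2)$. Using the last inequality in (\ref{OvalIneq}), we get
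$$\tr_TQ = -p\,\Delta_{\Sigma}\phi - \phi\,am_1|A|^2 + O(p\phi^2).$$
By (\ref{Supersol}), the third inequality in (\ref{OvalIneq}), and $\phi \leq \epsilon\rho^{-2}$, for small $\epsilon$ we have
\begin{equation}\label{TraceQ}
\tr_TQ \geq \phi\left(\frac{p}{40\rho^2} + \frac{m_1^2|A|^2}{\kappa}\right) > 0.
\end{equation}
Write $Q = \phi\kappa\,ds^2 + Q'$. Then $|Q'| \leq (1+C\epsilon)|m_1||A| + Cp\phi$, hence
$$|Q'|^2 \leq 2m_1^2|A|^2 + Cp^2\phi^2.$$
Also $|ds| \geq 1/|f_s| = 1/\phi$. Therefore
$$|\mu|^2R = 2\phi\kappa|ds|^2\tr_TQ + (\tr Q')^2 - |Q'|^2 \geq \frac{\kappa p}{20\rho^2} - Cp^2\phi^2.$$
The right side is positive for small $\epsilon$, because $p \leq C\kappa$. Moreover $H > 0$ at this point, since otherwise (\ref{Trace}) applied to $-h$ would contradict (\ref{TraceQ}).

Reflection in $\{x_9 = 0\}$ exchanges the two loops, and it carries $\mu$ on one to $-\mu$ on the other. On the lower loop we thus have $R > 0$ and $H < 0$. Hence $R \geq 0$ everywhere, and the hypersurface is not mean convex.

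Finally, $R$ can vanish only where $\gamma(s) = 0$, that is, on two copies of $\Sigma$. Along an $(n-1)$-plane the restriction of $h$ to the plane vanishes, so $R \leq 0$ by (\ref{Gauss}). Such a plane would lie in a copy of $\Sigma$, which is impossible because $A \neq 0$. The same argument applies to the product with $\R^{n-8}$.
\end{proof}

\section{Discussion}\label{Discussion}
The two critical dimensions come from one linear inequality. Both examples in Section \ref{ThirdProof} start from a complete minimal hypersurface $\Sigma \subset \R^n$ and a positive function with
$$\Delta_{\Sigma}\psi + |A|^2\psi < 0.$$
When $\Sigma$ is a hyperplane, $\psi$ is a nonconstant positive superharmonic function on $\R^{n-1}$, and these exist exactly when $n \geq 4$. When $\Sigma$ is not a hyperplane, the existence of $\psi$ makes $\Sigma$ stable, which requires $n \geq 8$. Theorems \ref{Main1} and \ref{Main2} show that the same thresholds govern all complete hypersurfaces with $R \geq 0$, whether or not they are close to such a model.

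The hypotheses enter in specific places. Completeness of $M$ is what makes the minimal hypersurface in Section \ref{FirstProof} complete. The condition $R \geq 0$ enters there through (\ref{Trace}), and it cannot be replaced by the nonnegativity of a higher symmetric function of the principal curvatures. For those, Huang and Wu \cite{HW1} found closed hypersurfaces that are not mean convex.

We end with two questions that are not addressed here.
\begin{enumerate}
\item The hypersurfaces in Theorem \ref{Main3}(b) intersect themselves. Can they be chosen properly embedded?
\item In Sacksteder's theorem the hypersurface bounds a convex set. Does a complete hypersurface of $\R^4$ with $R \geq 0$, other than a cylinder, bound an immersed mean convex domain?
\end{enumerate}

\end{document}
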